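\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\BB{{\mathcal B}}
\def\HH{{\mathcal H}}
\def\NN{{\mathcal N}}
\def\PP{{\mathcal P}}
\def\QQ{{\mathcal Q}}
\def\RR{{\mathcal R}}
\def\TT{{\mathcal T}}
\def\XX{{\mathcal X}}
\def\YY{{\mathcal Y}}
\def\Ht{\widetilde H}
\def\dist{\operatorname{dist}}
\def\grade{\operatorname{grade}}
\def\norm#1#2{\|#1\|_{#2}}
\def\dual#1#2{\langle#1\,,\,#2\rangle}
\def\next{\smallskip\noindent$\bullet$~}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{algorithm}[theorem]{Algorithm}

\title[Exponential convergence of $hp$-adaptive BEM]
{Exponential convergence of $hp$-adaptive BEM\\ on polygons and polyhedra without coarsening}
\author{Claude}
\date{Autonomous unpublished manuscript}
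\keywords{boundary element method (BEM), a~posteriori error estimate, $hp$-adaptivity, anisotropic refinement, exponential convergence}
\subjclass[2020]{65N38, 65N50, 65N15, 65N12}

\begin{document}

\begin{abstract}
We study an $hp$-adaptive boundary element method for the weakly-singular integral equation of the Laplacian on polygons and on open or closed polyhedral Lipschitz surfaces. The algorithm only refines. It is steered by residual estimators without $h$-weighting factor: that of Faermann in 2D, and a new one in 3D whose constants depend neither on the polynomial degree nor on the aspect ratio of the elements. For data that are analytic up to finitely many unknown point singularities, we prove that the energy error of every iterate is at most $C\exp(-\beta N^{1/2})$ in 2D and $C\exp(-\beta N^{1/4})$ in 3D, where $N$ is the number of unknowns. These are the rates of a~priori designed geometric meshes. For arbitrary data in $H^{1/2}$ the algorithm converges, and in 2D it attains the accuracy of the best $hp$-space with at most a logarithmic excess in the dimension. No saturation assumption and no small parameter is needed.
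\end{abstract}

\maketitle

\section{Introduction}

\noindent
Adaptive boundary element methods (BEM) repeat the four steps
\begin{align}
 \boxed{\texttt{~solve~}}\quad\to\quad\boxed{\texttt{~estimate~}}\quad\to\quad
 \boxed{\texttt{~mark~}}\quad\to\quad\boxed{\texttt{~refine~}}
\end{align}
and thereby produce nested spaces $\XX_\ell$ of dimension $N_\ell$, Galerkin solutions $U_\ell\in\XX_\ell$, and error estimators $\mu_\ell$. One wants to know whether $U_\ell$ tends to the exact solution $u$ in the energy space $\HH$, and how fast in terms of $N_\ell$.

Feischl, F\"uhrer, Mitscha-Eibl, Praetorius, and Stephan~\cite{ffmps} proved $\mu_\ell\to0$ for two estimators that carry no mesh-size weight, the two-level estimator and that of Faermann \cite{fae00,fae02}. For the latter this gives $U_\ell\to u$, but no rate. Optimal rates are known for the weighted-residual estimator~\cite{fkmp,gan}, for functional-type estimators~\cite{bfpp}, and, under a saturation assumption, for the two-level estimator~\cite{prs}. These works fix the polynomial degree and use shape-regular meshes, and their rates are algebraic.

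A~priori designed spaces do much better. For piecewise analytic data on the boundary of a domain in $\R^d$, $d=2,3$, geometric meshes and growing degrees lead to
\begin{align}\label{eq:exp}
 \norm{u-U_\ell}\HH\le C\exp\big(-\beta N_\ell^{1/(2d-2)}\big);
\end{align}
see~\cite{bgs} for polygons and~\cite{hms99,hms08} for surfaces. For $d=3$, the elements become arbitrarily thin along the edges. Algorithms which aim to find such spaces automatically were proposed in~\cite{hms01,heu}. To our knowledge, \eqref{eq:exp} has not been proved for any of them.

More is known for finite elements. Beyond the one-dimensional theory of~\cite{gb}, the strategies of~\cite{dh,bd} reduce the error in each step, but come without a matching bound on the dimension. The method of~\cite{cnsv} yields near-best $hp$-spaces in one and two dimensions. It does so by repeated coarsening with the algorithm of~\cite{bin}. Degree-robust saturation and degree-robust algebraic rates were obtained recently in~\cite{dl,cdgv}. We know of no adaptive finite or boundary element method that is proved to converge exponentially in the presence of edge singularities.

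The present work analyzes one algorithm, without coarsening, for the weakly-singular integral equation $Au=F$, and proves the following.
\begin{itemize}
\item If $F$ is analytic up to finitely many point singularities, whose positions the algorithm does not know, then \eqref{eq:exp} holds for all $\ell$. This is true on every polygon and every polyhedral Lipschitz surface, including screens (Theorem~\ref{thm:exp}).
\item For $d=3$, we construct an estimator that is reliable and efficient for all $F\in H^{1/2}(\Gamma)$, uniformly in the degree and in the aspect ratios. The algorithm converges for all such $F$ (Theorem~\ref{thm:3d}).
\item For $d=2$ and all $F\in H^{1/2}(\Gamma)$, the error is bounded, up to a constant, by that of every $hp$-space on a dyadic partition whose dimension is at most $cN_\ell/(p_\ell+1)$. The degree $p_\ell$ grows at most like the logarithm of the inverse error (Theorem~\ref{thm:2d}).
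\end{itemize}
The absence of an $h$-weight is an obstacle in~\cite{ffmps}. Here it is an advantage, since it allows us to do without inverse estimates for $A$ and their degree-dependent constants. The algorithm uses one degree on all elements and, for $d=3$, patchwise tensor-product meshes. As in~\cite{ffmps}, all integrals are assumed to be evaluated exactly.

\textbf{Outline.}
Section~\ref{sec:abstract} states the algorithm and bounds its complexity under two assumptions on the estimator (Proposition~\ref{prop:main}). These are verified for polygons in Section~\ref{sec:2d} and for polyhedra in Section~\ref{sec:3d}. Section~\ref{sec:exp} proves~\eqref{eq:exp}.

\textbf{Notation.}
The index $\ell$ refers to the steps of the algorithm, and a star marks objects used for comparison. We write $a\lesssim b$ if $a\le Cb$ with a constant that is independent of meshes, degrees, and $\ell$, and $a\simeq b$ if also $b\lesssim a$. In Sections~\ref{sec:abstract}--\ref{sec:3d}, these constants do not depend on $F$ either. Distances to subspaces are measured in $\HH$, and $\mathbf 1_\omega$ is the characteristic function of $\omega$.

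\section{Abstract setting}\label{sec:abstract}

\subsection{Model problem}
Let $\HH$ be a real Hilbert space, and let $A:\HH\to\HH^*$ satisfy
\begin{align}\label{eq:A}
 \norm{Av-Aw}{\HH^*}\le C_{\rm cont}\norm{v-w}\HH,\qquad
 C_{\rm mon}\norm{v-w}\HH^2\le\dual{Av-Aw}{v-w}
\end{align}
for all $v,w\in\HH$. Given $F\in\HH^*$, let $u$ solve $Au=F$. Each finite-dimensional subspace $\XX\subset\HH$ contains a unique $U$ with $\dual{F-AU}V=0$ for all $V\in\XX$, and
\begin{align}\label{eq:cea}
 \norm{F-AU}{\HH^*}\simeq\norm{u-U}\HH\lesssim\dist(u,\XX).
\end{align}

\subsection{Discretization}
All meshes will be described by partitions of a one-dimensional set. Let $\Lambda$ consist of $m$ copies of $[0,1]$, where some of the $2m$ endpoints are identified. An \emph{interval of level $k\ge2$} is a closed dyadic subinterval of length $2^{-k}$ of one of the copies. Let $\TT_0$ consist of the intervals of level $2$.

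A \emph{partition} $\TT$ arises from $\TT_0$ by finitely many bisections. We write $\BB(\TT)$ for the set of intervals that were bisected, so that $\#\TT=\#\TT_0+\#\BB(\TT)$. The sets $\BB(\TT)$ are exactly the finite sets of intervals which contain the parent of each of their members of level greater than $2$. We say that $\TT'$ \emph{refines} $\TT$ if $\BB(\TT)\subseteq\BB(\TT')$. The endpoints of the intervals of $\TT$ form the set of nodes $\NN(\TT)\subset\Lambda$. A partition is \emph{graded} if any two of its intervals that meet in $\Lambda$ differ by at most one level.

For a partition $\QQ$, define $\grade(\QQ)$ by bisecting every interval that meets an interval of $\BB(\QQ)$ of the same level. The following fact is standard.

\begin{lemma}\label{lem:grade}
$\grade(\QQ)$ is a graded partition. It refines $\QQ$, depends monotonically on $\QQ$, and satisfies $\#\BB(\grade(\QQ))\le(2m+1)\,\#\BB(\QQ)$.
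\end{lemma}

\begin{proof}
If two intervals of the same level meet, so do their parents. Hence $\grade(\QQ)$ is a partition. An interval meets at most $2m+1$ intervals of its own level, which gives the bound. Suppose that $I,K\in\grade(\QQ)$ meet, where $I$ has level $k$ and $K$ has level at least $k+2$. The ancestor $K'$ of $K$ of level $k+1$ was bisected and therefore meets some $K''\in\BB(\QQ)$ of level $k+1$. One endpoint $x$ of $K'$ lies in $I$, and the other one is the midpoint of the parent of $K'$. Since $K''$ contains one of these two points, its parent contains $x$. This parent has level $k$ and belongs to $\BB(\QQ)$. Thus $I$ was bisected, a contradiction.
\end{proof}

To each partition $\TT$ and each degree $p\in\N_0$ belongs a finite-dimensional space $\XX(\TT,p)\subset\HH$. We assume that it grows under refinement of $\TT$ and with $p$, and that $\bigcup_\TT\XX(\TT,2)$ is dense in $\HH$.

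\subsection{Error estimator and assumptions}
Let $\TT$ be graded, let $p\ge2$, and let $U\in\XX(\TT,p)$ be the Galerkin solution. Suppose that we can compute indicators $\mu(z)\ge0$ for $z\in\NN(\TT)$. Set
\begin{align*}
 \mu(\RR):=\Big(\sum_{z\in\RR}\mu(z)^2\Big)^{1/2}\quad\text{for }\RR\subseteq\NN(\TT),
 \qquad \mu:=\mu(\NN(\TT)).
\end{align*}
We make two assumptions, with constants independent of $F$, $\TT$, and $p$.
\begin{itemize}
\item[(A1)] The estimator is reliable and efficient:
$C_{\rm eff}^{-1}\,\mu\le\norm{F-AU}{\HH^*}\le C_{\rm rel}\,\mu$.
\item[(A2)] It is locally reliable at a lower degree: Let $\TT'$ be any partition that refines $\TT$, and let $\RR$ consist of the endpoints of the intervals in $\TT\setminus\TT'$. Then
\begin{align*}
 |\dual{F-AU}V|\le C_{\rm loc}\,\mu(\RR)\,\norm V\HH\quad\text{for all }V\in\XX(\TT',p-2).
\end{align*}
\end{itemize}

\subsection{Adaptive algorithm}
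The algorithm keeps a partition $\QQ_\ell$, which need not be graded, and a counter $a(I)$ for each interval.

\begin{algorithm}\label{alg}
{\sc Input:} $F\in\HH^*$. Set $\QQ_0:=\TT_0$, $p_0:=2$, and $a(I):=0$ for all $I$.\\
For $\ell=0,1,2,\dots$ do:
\begin{itemize}
\item[\rm(i)] Set $\TT_\ell:=\grade(\QQ_\ell)$ and compute the Galerkin solution $U_\ell\in\XX_\ell:=\XX(\TT_\ell,p_\ell)$.
\item[\rm(ii)] Compute the indicators $\mu_\ell(z)$, the estimator $\mu_\ell$, and $\mu_\ell(I):=\mu_\ell(\NN(\TT_\ell)\cap I)$ for all $I\in\QQ_\ell$.
\item[\rm(iii)] \emph{($p$-step)} If $\mu_\ell\le2^{2-p_\ell}\mu_0$, set $p_{\ell+1}:=p_\ell+2$ and $\QQ_{\ell+1}:=\QQ_\ell$.
\item[\rm(iv)] \emph{($h$-step)} Otherwise, set $p_{\ell+1}:=p_\ell$ and increase $a(I)$ by
\begin{align*}
 a_\ell(I):=\mu_\ell(I)^2\big/\max_{K\in\QQ_\ell}\mu_\ell(K)^2\quad\text{for all }I\in\QQ_\ell.
\end{align*}
Obtain $\QQ_{\ell+1}$ by bisecting all $I\in\QQ_\ell$ with $a(I)\ge1$.
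\end{itemize}
{\sc Output:} Nested spaces $\XX_\ell$, Galerkin solutions $U_\ell$, and estimators $\mu_\ell$.
\end{algorithm}

Step $\ell=0$ is always a $p$-step. If $\mu_0=0$, then $U_0=u$, so we assume $\mu_0>0$ throughout.

\subsection{Remarks}
We comment on the assumptions and on the two kinds of steps.

\next\textbf{The lower degree in (A2).}
Multiplication by a hat function localizes a piecewise polynomial and raises its degree by one, as in the partition of unity method~\cite{mb}. Undoing this increase with degree-independent constants is hard, and (A2) does not ask for it. The price is that (A2) cannot be applied to a test function which contains $U_\ell$.

\next\textbf{The $p$-step.}
The rule in (iii) compensates for this. During an $h$-step, the last Galerkin solution of degree $p_\ell-2$ is about as accurate as $U_\ell$, and it takes the place of $U_\ell$ in the test function.

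\next\textbf{The $h$-step.}
Accumulating indicators over several steps is related to the modified error functionals of Binev and DeVore~\cite{bdv}. The counting argument below is a deterministic analogue of that for adaptive sampling in~\cite{adk}. It needs no reduction of the indicators under refinement.

\subsection{Abstract convergence analysis}
The next proposition compares the algorithm with an arbitrary partition, graded or not.

\begin{proposition}\label{prop:main}
Suppose {\rm(A1)--(A2)}. There are $\delta,C>0$, which depend only on $m$ and on the constants in \eqref{eq:A} and {\rm(A1)--(A2)}, such that the following holds for all $F\in\HH^*$. First, $p_\ell\to\infty$ and
\begin{align}\label{eq:error}
 \norm{u-U_\ell}\HH\le C\,2^{-p_\ell}\mu_0\quad\text{for all }\ell\in\N_0.
\end{align}
Second, if a partition $\TT_\star$ and a number $\bar p$ satisfy
\begin{align}\label{eq:compare}
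 \dist(u,\XX(\TT_\star,q))\le\delta\,2^{-q}\mu_0\quad\text{for all even $q$ with }2\le q\le\bar p-2,
\end{align}
then every step $\ell$ with $p_\ell\le\bar p$ satisfies
\begin{align}\label{eq:count}
 \#\TT_\ell-\#\TT_0\le C\,(\#\TT_\star-\#\TT_0)
 \quad\text{and}\quad
 \ell\le p_\ell/2+C\,(\#\TT_\star-\#\TT_0).
\end{align}
\end{proposition}

\begin{proof}
By (A1) and \eqref{eq:cea}, we have $\norm{u-U_\ell}\HH\simeq\mu_\ell$. This gives \eqref{eq:error} for $\ell=0$. For $\ell\ge1$, let $k<\ell$ be the last $p$-step before $\ell$, and put $q:=p_\ell-2=p_k$. Then
\begin{align}\label{eq:old}
 U_k\in\XX(\TT_\ell,q)\quad\text{and}\quad\norm{u-U_k}\HH\simeq\mu_k\le4\cdot2^{-q}\mu_0.
\end{align}
With \eqref{eq:cea}, this proves \eqref{eq:error}.

\next Assume \eqref{eq:compare}, and let $\ell$ be an $h$-step with $p_\ell\le\bar p$. Then $2^{-q}\mu_0<\mu_\ell$. Hence there is $V_\star\in\XX(\TT_\star,q)$ with $\norm{u-V_\star}\HH\le\delta\mu_\ell$. We take $\delta\le1$, so that \eqref{eq:old} gives $\norm{V_\star-U_k}\HH\lesssim\mu_\ell$. Define $\TT'$ by $\BB(\TT')=\BB(\TT_\ell)\cup\BB(\TT_\star)$. Then $V_\star-U_k\in\XX(\TT',p_\ell-2)$. Let $\RR$ be the set from (A2), and let $r:=F-AU_\ell$. Strong monotonicity, Galerkin orthogonality, and (A1)--(A2) yield
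\begin{align*}
 \mu_\ell^2\lesssim\dual r{u-U_\ell}=\dual r{u-V_\star}+\dual r{V_\star-U_k}
 \lesssim\delta\,\mu_\ell^2+\mu_\ell(\RR)\,\mu_\ell.
\end{align*}
We fix $\delta$ so small that the first term can be absorbed, and obtain $\mu_\ell\lesssim\mu_\ell(\RR)$.

Each $K\in\TT_\ell\setminus\TT'$ belongs to $\BB(\TT_\star)$. So does the interval $I\in\QQ_\ell$ which contains $K$. Moreover, a node lies in at most $2m$ intervals of $\QQ_\ell$. Therefore,
\begin{align}\label{eq:share}
 \sum_{I\in\QQ_\ell}\mu_\ell(I)^2\le2m\,\mu_\ell^2\lesssim\mu_\ell(\RR)^2
 \le\sum_{I\in\QQ_\ell\cap\BB(\TT_\star)}\mu_\ell(I)^2.
\end{align}

\next Divide \eqref{eq:share} by the maximum in (iv), and sum over all $h$-steps before some step $\ell$ with $p_\ell\le\bar p$. For the values of the counters at the beginning of this step, we get
\begin{align*}
 \sum_Ia(I)\lesssim\sum_{I\in\BB(\TT_\star)}a(I).
\end{align*}
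Each increment is at most $1$, and an interval receives no further increment once its counter has reached $1$. Thus $a(I)<2$ for all $I$. On the other hand, $a(I)\ge1$ for all $I\in\BB(\QQ_\ell)$. It follows that $\#\BB(\QQ_\ell)\lesssim\#\BB(\TT_\star)$, and Lemma~\ref{lem:grade} gives the first bound in \eqref{eq:count}. Each $h$-step bisects at least one interval, and fewer than $p_\ell/2$ $p$-steps precede $\ell$. This gives the second bound.

\next By density, every $\bar p$ admits some $\TT_\star$ with \eqref{eq:compare}. By \eqref{eq:count}, only finitely many steps have $p_\ell\le\bar p$. Hence $p_\ell\to\infty$.
\end{proof}

\section{Weakly-singular integral equation on polygons}\label{sec:2d}

\subsection{Model problem}
We state the problem for $d=2,3$. Let $\Omega\subset\R^d$ be a bounded polyhedral Lipschitz domain, with diameter less than $1$ if $d=2$. Let $\Gamma$ be $\partial\Omega$ or a relatively open polygonal part of $\partial\Omega$ with Lipschitz boundary. With the fundamental solution $G$ of $-\Delta$, consider
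\begin{align}\label{eq:symm}
 (Au)(x):=\int_\Gamma G(x-y)\,u(y)\,d\Gamma(y)=F(x)\quad\text{for }x\in\Gamma.
\end{align}
We use the following facts from~\cite{cos,mcl}. The spaces $H^s(\Gamma)$, $0\le s\le1$, form an interpolation scale, with dual spaces $\Ht^{-s}(\Gamma)$. The operator $A:\Ht^{-1/2+s}(\Gamma)\to H^{1/2+s}(\Gamma)$ is bounded for $|s|<1/2$, and it is elliptic for $s=0$. Hence \eqref{eq:A} holds with $\HH=\Ht^{-1/2}(\Gamma)$ and $\HH^*=H^{1/2}(\Gamma)$. We equip the latter space with the norm
\begin{align*}
 \norm g{1/2}^2:=\norm g{L^2(\Gamma)}^2+|g|_{H^{1/2}(\Gamma)}^2,\qquad
 |g|_{H^{1/2}(\omega)}^2:=\int_\omega\int_\omega\frac{|g(x)-g(y)|^2}{|x-y|^d}\,d\Gamma(x)\,d\Gamma(y).
\end{align*}
If at most two of the functions $g_z$ are nonzero at almost every point, then at most four of the differences $g_z(x)-g_z(y)$ are nonzero. Consequently,
\begin{align}\label{eq:overlap}
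 \Big\|\sum_zg_z\Big\|_{1/2}^2\le4\sum_z\norm{g_z}{1/2}^2.
\end{align}

\subsection{Discretization}
For the rest of this section, let $d=2$. We identify $\Lambda$ with $\overline\Gamma$ by parametrizing each side affinely over $[0,1]$. Let $\XX(\TT,p):=\PP^p(\TT)$ be the space of piecewise polynomials of degree at most $p$. An \emph{$hp$-space} $\YY$ is given by an arbitrary partition $\TT_\star$ and arbitrary degrees $p_I\in\N_0$ for $I\in\TT_\star$. It consists of all functions that are polynomials of degree at most $p_I$ on each $I$.

\subsection{Faermann's error estimator}
For $z\in\NN(\TT)$, let $\omega_z$ be the union of the intervals that contain $z$. Following~\cite{fae00}, we set
\begin{align}\label{eq:faermann}
 \mu(z):=|F-AU|_{H^{1/2}(\omega_z)}.
\end{align}

\begin{theorem}\label{thm:2d}
The estimator \eqref{eq:faermann} satisfies {\rm(A1)--(A2)}, and Algorithm~\ref{alg} yields $U_\ell\to u$ for all $F\in H^{1/2}(\Gamma)$. There are $c,C>0$, which depend only on $\Gamma$, such that
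\begin{align}\label{eq:instance}
 \norm{u-U_\ell}\HH\le C\dist(u,\YY)
 \quad\text{for all $\ell$ and all $hp$-spaces with }\dim\YY\le\frac{c\,N_\ell}{p_\ell+1}.
\end{align}
Moreover, $p_\ell\le\log_2(C\mu_0/\norm{u-U_\ell}\HH)$ unless $U_\ell=u$.
\end{theorem}

Property (A1) is due to Faermann. It comes out of the proof of (A2), which we give first.

\begin{proof}[Proof of {\rm(A1)--(A2)} for Theorem~\ref{thm:2d}]
Let $r:=F-AU$. Since the $\omega_z$ overlap at most twice, $\mu\lesssim\norm r{1/2}$. Let $\varphi_z$ be the hat function of $z$, let $\langle g\rangle_z$ be the mean of $g$ over $\omega_z$, and set
\begin{align}\label{eq:dz}
 d_zg:=\varphi_z\,(g-\langle g\rangle_z).
\end{align}
Since $\TT$ is graded, $\int_\Gamma|\varphi_z(x)-\varphi_z(y)|^2|x-y|^{-2}\,d\Gamma(y)\lesssim|\omega_z|^{-1}$. For $x\in\omega_z$, the difference $d_zr(x)-d_zr(y)$ is the sum of $(\varphi_z(x)-\varphi_z(y))(r(x)-\langle r\rangle_z)$ and $\varphi_z(y)(r(x)-r(y))$. Together with $\norm{r-\langle r\rangle_z}{L^2(\omega_z)}^2\le|\omega_z|\,\mu(z)^2$, this shows $\norm{d_zr}{1/2}\lesssim\mu(z)$.

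For a set $\RR$ of nodes, let $E:=\sum_{z\in\RR}d_z$. By \eqref{eq:overlap}, $\norm{Er}{1/2}\lesssim\mu(\RR)$. The $L^2$-adjoint of $1-E$ is
\begin{align}\label{eq:adjoint}
 (1-E)^*\psi=\Big(1-\sum_{z\in\RR}\varphi_z\Big)\psi
 +\sum_{z\in\RR}\Big(\int\varphi_z\psi\Big)\frac{\mathbf 1_{\omega_z}}{|\omega_z|}.
\end{align}
For the set $\RR$ of (A2), the first term vanishes on all intervals of $\TT\setminus\TT'$. Thus $(1-E)^*V\in\PP^{p-1}(\TT)$ for $V\in\PP^{p-2}(\TT')$. Galerkin orthogonality gives $\dual rV=\dual{Er}V$, and (A2) follows. For $\RR=\NN(\TT)$, the operator $(1-E)^*$ maps $L^2(\Gamma)$ into $\PP^0(\TT)$. Hence $r=Er$, which completes (A1).
\end{proof}

To compare with spaces of arbitrary degree, we need to trade degree for intervals. The point of the next lemma is that one partition serves all degrees $q$.

\begin{lemma}\label{lem:trade}
For every $hp$-space $\YY$ and $0<\eta\le1/2$, there is a partition $\TT$ with $\#\TT\lesssim\eta^{-1}\dim\YY$ and
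\begin{align*}
 \dist(y,\PP^q(\TT))\lesssim\eta^{q+1}\norm y\HH\quad\text{for all }y\in\YY\text{ and }q\in\N_0.
\end{align*}
The hidden constants depend only on $\Gamma$.
\end{lemma}

We postpone its proof and first conclude that of the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:2d}]
Convergence and the bound on $p_\ell$ follow from Proposition~\ref{prop:main}. Note that $\#\TT_\ell=N_\ell/(p_\ell+1)$. For \eqref{eq:instance}, it is thus enough to show that $\norm{u-y}\HH\le\delta_1\norm{u-U_\ell}\HH$ for some $y\in\YY$ implies $\#\TT_\ell\lesssim\dim\YY$, where $\delta_1>0$ depends only on $\Gamma$. By \eqref{eq:error}, we can choose $\delta_1$ such that
\begin{align*}
 \norm{u-y}\HH\le\tfrac\delta2\,2^{-p_\ell}\mu_0.
\end{align*}
Raising all degrees of $\YY$ to at least $2$ at most triples the dimension, so we may assume $U_0\in\YY$. We have $\norm{y-U_0}\HH\lesssim\mu_0$. Apply Lemma~\ref{lem:trade} to $y-U_0$, with $\eta$ sufficiently small in terms of $\Gamma$. We obtain a partition $\TT$ with $\#\TT\lesssim\dim\YY$ and $\dist(y,\PP^q(\TT))\le\frac\delta2\,2^{-q}\mu_0$ for all $q\ge2$. This partition satisfies \eqref{eq:compare} with $\bar p=p_\ell$, and \eqref{eq:count} gives the claim.
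\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:trade}]
Let $I$ be an interval of the partition of $\YY$, and let $M=M_I:=p_I+1$. Let $\gamma:[-1,1]\to I$ be affine and onto, and set $\hat y:=|\gamma'|\,y\circ\gamma$. Then
\begin{align*}
 t(\theta)=t_I(\theta):=\hat y(\cos\theta)\sin\theta=\sum_{k=1}^Mc_k\sin k\theta.
\end{align*}
We write $\|t\|$ for the norm in $L^2(0,\pi)$.

\next Define $g_I$ by $g_I(\gamma(\cos\theta)):=t(\theta)$ on $I$ and by zero elsewhere. Then $\dual{g_I}y=\|t\|^2$. In the conformal coordinates $(\varrho e^{i\theta}+\varrho^{-1}e^{-i\theta})/2$, $\varrho>1$, $0<\theta<\pi$, of the upper half-plane, the function $\sum_kc_k\varrho^{-k}\sin k\theta$ has the trace $g_I\circ\gamma$ on $[-1,1]$ and the trace zero on the rest of $\R$. Its Dirichlet integral is $\frac\pi2\sum_kkc_k^2\le M\|t\|^2$. The trace theorem and the scale invariance of the $H^{1/2}$-seminorm give $\norm{g_I}{1/2}^2\lesssim M\|t\|^2$. Testing $y$ with $\sum_Ig_I/M_I$ and using \eqref{eq:overlap}, we obtain
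\begin{align}\label{eq:inverse}
 \sum_IM_I^{-1}\|t_I\|^2\lesssim\norm y\HH^2.
\end{align}

\next Let $w(x):=M^{-1}\sqrt{1-x^2}+M^{-2}$. Bisect $[-1,1]$ repeatedly until each piece $K$ satisfies $|K|\le\eta\min_Kw$. The parent of $K$ contains a point $x'$ with $\eta w(x')<2|K|$. Since $w(x)\le w(x')+(2|x-x'|\,w(x'))^{1/2}$, we get $\eta w\lesssim|K|$ on $K$. The number of pieces is therefore at most $C\eta^{-1}\int_{-1}^1dx/w\lesssim M/\eta$. Doing this for every $I$ defines $\TT$.

\next Let $y^*(x)$ be the maximum of $|\hat y|$ on the complex disc $|\zeta-x|\le w(x)$. We claim that
\begin{align}\label{eq:maximal}
 \int_{-1}^1w\,(y^*)^2\,dx\lesssim M^{-1}\|t\|^2.
\end{align}
Write $x=\cos\theta$ with $0\le\theta\le\pi$, and $\zeta=\cos\vartheta$ with $0\le\operatorname{Re}\vartheta\le\pi$. Then
\begin{align*}
 |\zeta-x|=2\,\big|\sin\tfrac{\vartheta-\theta}2\big|\,\big|\sin\tfrac{\vartheta+\theta}2\big|
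 \gtrsim|\vartheta-\theta|\,(\sin\theta+|\vartheta-\theta|).
\end{align*}
Hence $|\zeta-x|\le2w(x)$ implies $|\vartheta-\theta|\le C_0/M$ with an absolute constant $C_0$. Put $t^*(\theta):=\sum_{k\ge0}(C_0/M)^k|t^{(k)}(\theta)|/k!$. This bounds $|t|$ on the disc $|\vartheta-\theta|\le C_0/M$, and $\|t^{(k)}\|\le M^k\|t\|$ gives $\|t^*\|\le e^{C_0}\|t\|$.

Let $\Psi$ be a primitive of $\hat y$. Since $\frac d{d\vartheta}\Psi(\cos\vartheta)=-t(\vartheta)$, we have $|\Psi(\zeta)-\Psi(x)|\le C_0t^*(\theta)/M$ for $|\zeta-x|\le2w(x)$. Cauchy's estimate yields $w(x)\,y^*(x)\le C_0t^*(\theta)/M$. With $|dx|\le Mw\,d\theta$, this proves \eqref{eq:maximal}.

\next Let $\Pi$ denote the piecewise $L^2$-projection onto polynomials of degree $q$. On a piece $K$, the Taylor polynomial of $\hat y$ at any $x\in K$ has error at most $2\eta^{q+1}y^*(x)$. Hence
\begin{align*}
 |K|\,\norm{\hat y-\Pi\hat y}{L^2(K)}^2\le4\eta^{2q+2}\int_Kw\,(y^*)^2\,dx.
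\end{align*}
The left-hand side does not change when we pass from $\hat y$ to $y$ and from $K$ to $\gamma(K)$. Since $y-\Pi y$ has mean zero on each interval of $\TT$, duality and the Poincar\'e inequality in $H^{1/2}$ give $\norm{y-\Pi y}\HH^2\lesssim\sum_{K\in\TT}|K|\,\norm{y-\Pi y}{L^2(K)}^2$. Now \eqref{eq:maximal} and \eqref{eq:inverse} conclude the proof.
\end{proof}

\section{Weakly-singular integral equation on polyhedra}\label{sec:3d}

\subsection{Discretization}
Consider \eqref{eq:symm} for $d=3$. We fix a conforming decomposition of $\overline\Gamma$ into plane, strictly convex quadrilaterals $P$, called \emph{patches}, with bilinear parametrizations $\gamma_P:[0,1]^2\to P$. The two variables $x_1,x_2$ of $\gamma_P$ carry different labels $b_1,b_2\in\{1,\dots,m\}$, which depend on $P$. If two patches share an edge, we require that they induce the same parametrization of it, by variables with the same label. The words \emph{edge} and \emph{vertex} always refer to the patches.

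Such a decomposition exists for every $\Gamma$. Take the barycentric subdivision of any triangulation. Its nodes can be colored by $1,2,3$ so that every triangle has all three colors. Split each triangle into three quadrilaterals by joining its centroid to the midpoints of its sides. In each quadrilateral, place the origin at the corner of the triangle, and label each variable by the color of the corner towards which it runs. One may then split the labels as far as the matching condition permits, which makes the refinement more local.

Let $\Lambda$ consist of one copy of $[0,1]$ for each label, with \emph{all} $2m$ endpoints identified to a single node $o$. A partition $\TT$ is thus a family $\TT^1,\dots,\TT^m$ of partitions of $[0,1]$. We call the intervals that contain $o$ \emph{end intervals}. The elements on $P$ are the sets $\gamma_P(I\times K)$ with $I\in\TT^{b_1}$ and $K\in\TT^{b_2}$. Their aspect ratios are unbounded, even if $\TT$ is graded.

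We pull back functions by $g_P:=g\circ\gamma_P$ and densities by $\psi^P:=j_P\,\psi\circ\gamma_P$, where the area element $j_P$ is a positive affine function. Then $\dual g\psi=\sum_P\int_{(0,1)^2}g_P\,\psi^P\,dx$. We define
\begin{align*}
 \XX(\TT,p):=\big\{\psi\,:\,\psi^P\in\PP^p(\TT^{b_1})\otimes\PP^p(\TT^{b_2})\text{ for all }P\big\}.
\end{align*}
On parallelograms, this is the usual space of piecewise polynomials.

\subsection{An anisotropic error estimator}
Let $\TT$ be graded. We localize the residual by a partition of unity, as in~\cite{cms}, but to strips instead of node patches. Moreover, we subtract means across the strip only.

Let $z\ne o$ be a node of $\TT^b$, and let $d_z$ be the operator \eqref{eq:dz} on $[0,1]$. Define $D_zg$ by applying $d_z$ to $g_P$ in the variable with label $b$. On patches without such a variable, set $D_zg:=0$.

The node $o$ stands for all edges. For each label $b$, let $\chi_b^0$ be the continuous function which equals $1$ on the first interval of $\TT^b$, is affine on the second one, and vanishes on the rest. Define $\chi_b^1$ in the same way at the other end, and set $\chi_b^*:=1-\chi_b^0-\chi_b^1$.

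For each edge $e$, fix an adjacent patch. Let $g_e(t)$ be the mean of the pullback of $g$ over the end interval transversal to $e$, where $t\in[0,1]$ is the parameter of $e$. For each vertex $v$, fix an adjacent patch, and let $g_v$ be the mean of the pullback of $g$ over the element at $v$. Set
\begin{align}\label{eq:S}
 (Sg)_P(x):=\sum_{\alpha_1,\alpha_2\in\{0,1,*\}}\chi_{b_1}^{\alpha_1}(x_1)\,\chi_{b_2}^{\alpha_2}(x_2)\,g_P^{\alpha_1\alpha_2}(x).
\end{align}
Here $g_P^{**}:=g_P$. For $\alpha,\alpha'\in\{0,1\}$, we put $g_P^{\alpha*}:=g_e(x_2)$ with the edge $e$ where $x_1=\alpha$, and $g_P^{*\alpha}:=g_e(x_1)$ with the edge $e$ where $x_2=\alpha$. Finally, $g_P^{\alpha\alpha'}:=g_v$ with $v=\gamma_P(\alpha,\alpha')$. With $D_o:=1-S$, the indicators read
\begin{align}\label{eq:aniso}
 \mu(z):=\norm{D_z(F-AU)}{1/2}\quad\text{for all }z\in\NN(\TT).
\end{align}
Like \eqref{eq:faermann}, they are Sobolev--Slobodeckij integrals and contain no power of the mesh-size.

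\begin{theorem}\label{thm:3d}
The estimator \eqref{eq:aniso} satisfies {\rm(A1)--(A2)} with constants that depend only on $\Gamma$ and its patches. In particular, Proposition~\ref{prop:main} applies, and Algorithm~\ref{alg} yields $U_\ell\to u$ for all $F\in H^{1/2}(\Gamma)$.
\end{theorem}

The proof rests on the following stability estimate.

\begin{lemma}\label{lem:stable}
For graded $\TT$ and all $g\in H^{1/2}(\Gamma)$, it holds that $\sum_{z\in\NN(\TT)}\norm{D_zg}{1/2}^2\lesssim\norm g{1/2}^2$.
\end{lemma}

\begin{proof}
By interpolation, it suffices to prove the estimate with $H^{1/2}(\Gamma)$ replaced by $L^2(\Gamma)$ and by $H^1(\Gamma)$. Recall that $g\in H^1(\Gamma)$ means that all $g_P$ lie in $H^1$ and that their traces agree on common edges.

\next Let $z\ne o$ be a node of $\TT^b$. In one variable, the Poincar\'e inequality and the grading give
\begin{align*}
 \norm{d_zf}{L^2(0,1)}\le\norm f{L^2(\omega_z)}\quad\text{and}\quad
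 \norm{(d_zf)'}{L^2(0,1)}\lesssim\norm{f'}{L^2(\omega_z)}.
\end{align*}
Moreover, $d_z$ commutes with the derivative in the other variable. Summing over $z$, we get both estimates patchwise. On an edge with label $b$, the trace of $D_zg$ from either side is $d_z$ applied to the trace of $g$. On every other edge it is zero, since $\varphi_z(0)=\varphi_z(1)=0$. Hence $D_zg\in H^1(\Gamma)$.

\next It remains to bound $S$. On an edge $e$ with label $b$ and endpoints $v_0,v_1$, the trace of $Sg$ from either side is $\chi_b^*g_e+\chi_b^0g_{v_0}+\chi_b^1g_{v_1}$. So the traces agree. Let $h$ be the length of the shortest end interval. All end intervals meet in $o$, so their lengths lie in $[h,2h]$. Thus $\chi_b^0$ and $\chi_b^1$ have supports of length at most $6h$ and slopes $O(1/h)$. By the Cauchy--Schwarz inequality,
\begin{align*}
 h^{1/2}\norm{g_e}{L^2(0,1)}+h\,|g_v|\lesssim\norm g{L^2(\Gamma)}
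 \quad\text{and}\quad
 h^{1/2}\norm{g_e'}{L^2(0,1)}\lesssim\norm g{H^1(\Gamma)}.
\end{align*}
The first estimate gives the $L^2$-bound. The second controls the terms of $\partial_1(Sg)_P$ in which the derivative falls on some $g_e$. The terms in which it falls on a cut-off function add up to
\begin{align}\label{eq:cutoff}
 \sum_{\alpha\in\{0,1\}}(\chi_{b_1}^\alpha)'(x_1)\Big[\chi_{b_2}^*(x_2)\,(g_P^{\alpha*}-g_P)
 +\sum_{\alpha'\in\{0,1\}}\chi_{b_2}^{\alpha'}(x_2)\,(g_P^{\alpha\alpha'}-g_P^{*\alpha'})\Big].
\end{align}
Apply the one-dimensional Poincar\'e inequality on the segments that cross an edge $e$. It shows that $g_P-g_e$ has $L^2$-norm $O(h\norm g{H^1(\Gamma)})$ on the strip of width $6h$ along $e$. The corner squares of side $6h$ around a vertex $v$ are connected through edges. The Poincar\'e inequality on their union gives the same bound for $g_P-g_v$ on each of them. By the triangle inequality, it also holds there for $g_v-g_e$, if $v\in e\subset P$. Hence \eqref{eq:cutoff} has $L^2$-norm $O(\norm g{H^1(\Gamma)})$. The derivative $\partial_2$ is treated in the same way.
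\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3d}]
Let $r:=F-AU$. Lemma~\ref{lem:stable} gives $\mu\lesssim\norm r{1/2}$. Given a set $\RR$ of nodes, let $E_b$ be the sum of the $D_z$ over all nodes $z\in\RR\setminus\{o\}$ of $\TT^b$. Put $S_\RR:=S$ if $o\in\RR$ and $S_\RR:=1$ otherwise, and define
\begin{align*}
 J:=S_\RR\,(1-E_1)\cdots(1-E_m).
\end{align*}
By \eqref{eq:overlap} and Lemma~\ref{lem:stable}, the operators $E_b$ and $S_\RR$ are uniformly bounded on $H^{1/2}(\Gamma)$, and $\norm{E_br}{1/2}\lesssim\mu(\RR)$. The identity
\begin{align*}
 1-J=(1-S_\RR)+S_\RR\sum_{b=1}^m(1-E_1)\cdots(1-E_{b-1})\,E_b
\end{align*}
therefore implies
\begin{align}\label{eq:J}
 \norm{r-Jr}{1/2}\lesssim\mu(\RR).
\end{align}

\next We now examine the $L^2$-adjoint $J^*=(1-E_m)^*\cdots(1-E_1)^*S_\RR^*$. By \eqref{eq:S}, the pullback $(S^*\psi)^P$ is a sum of three kinds of terms:
\begin{itemize}
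\item[(a)] the function $\chi_{b_1}^*(x_1)\,\chi_{b_2}^*(x_2)\,\psi^P(x)$;
\item[(b)] functions $\mathbf 1_I(x_i)\,\chi_b^*(t)\,f(t)$, where $I$ is an end interval, $t$ is the other variable, $b$ is its label, and $f$ is a sum of weighted integrals of pullbacks of $\psi$ across an edge;
\item[(c)] multiples of the characteristic functions of corner elements.
\end{itemize}
Since $\chi_b^*$ vanishes on the end intervals, $S^*\psi$ is constant in each variable on the end intervals of that variable. The operator $(1-E_b)^*$ acts by formula \eqref{eq:adjoint} in the variable with label $b$. Since $b_1\ne b_2$, each variable of a patch is affected by exactly one of these operators.

\next Let $\TT'$, $\RR$, and $V\in\XX(\TT',p-2)$ be as in (A2). Let $\TT''$ arise from $\TT'$ by undoing all bisections within the end intervals of $\TT$. If $o\notin\RR$, then $\TT''=\TT'$. If $o\in\RR$, we use (a)--(c). In both cases, $S_\RR^*V\in\XX(\TT'',p-1)$. Both endpoints of each interval in $\TT\setminus\TT''$ belong to $\RR\setminus\{o\}$. Hence \eqref{eq:adjoint} gives $J^*V\in\XX(\TT,p)$. Galerkin orthogonality shows $\dual rV=\dual{r-Jr}V$, and \eqref{eq:J} yields (A2).

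\next Finally, take $\RR=\NN(\TT)$ and any $\psi\in L^2(\Gamma)$. The first term of \eqref{eq:adjoint} is now supported in the end intervals, on which $S^*\psi$ is constant in the relevant variable. Hence $J^*\psi\in\XX(\TT,1)$. Thus $Jr=0$, and \eqref{eq:J} gives $\norm r{1/2}\lesssim\mu$. This completes (A1).
\end{proof}

\section{Exponential convergence}\label{sec:exp}

\subsection{Model problem and main result}
Let $d\in\{2,3\}$. For $d=2$, the patches are the sides of $\Gamma$. Each has one variable and its own label, and $\psi^P$ is defined as above.

We assume that $F\in H^{1/2+\sigma}(\Gamma)$ for some $\sigma>0$. Moreover, we assume that there are a neighborhood $O\subset\R^d$ of $\overline\Gamma$, a finite set $Z\subset\overline\Gamma$, and $C_F,\kappa>0$ such that $F$ is the restriction of a smooth function on $O\setminus Z$ with
\begin{align}\label{eq:data}
 |\partial^\alpha F(x)|\le C_F^{|\alpha|+1}\,\alpha!\,\dist(x,Z)^{-\kappa-|\alpha|}
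 \quad\text{for all }x\in O\setminus Z\text{ and }\alpha\in\N_0^d.
\end{align}
We may and do include all vertices in $Z$. Examples are all functions that are analytic near $\overline\Gamma$, and $F(x)=|x-x_0|^\tau$ with $x_0\in\Gamma$ and $\tau>0$. In this section, constants may depend on $F$.

\begin{theorem}\label{thm:exp}
Under these assumptions, let Algorithm~\ref{alg} be steered by \eqref{eq:faermann} for $d=2$ and by \eqref{eq:aniso} for $d=3$. Then there are $C,\beta>0$ such that
\begin{align*}
 \norm{u-U_\ell}\HH\le C\exp\big(-\beta N_\ell^{1/(2d-2)}\big)
 \quad\text{and}\quad
 \norm{u-U_\ell}\HH\le Ce^{-\beta\ell}
 \quad\text{for all }\ell\in\N_0.
\end{align*}
\end{theorem}

In view of Proposition~\ref{prop:main}, we have to find a partition with $O(\bar p)$ intervals that satisfies \eqref{eq:compare}. This requires analytic regularity of $u$. Sharp results of this type are found in~\cite{cdn}. A crude version suffices here, and we include its proof.

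For each label $b$, let $\Sigma_b\subset[0,1]$ be the finite set of all values that a variable with label $b$ takes at a point of $Z$. In particular, $0,1\in\Sigma_b$.

\begin{lemma}\label{lem:analytic}
There are $c,C,\lambda>0$ with the following property. Let $P$ be a patch, and let $x\in(0,1)^{d-1}$ satisfy $s_i:=\dist(x_i,\Sigma_{b_i})>0$ for all $i$. Then $u^P$ extends holomorphically to the polydisc $|\zeta_i-x_i|<c\,s_i$, and it is bounded there by $C(\min_is_i)^{-\lambda}$.
\end{lemma}

We again postpone the proof.

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Let $L\ge3$ and $n\in\N$. For each label $b$, bisect all intervals $I$ of level less than $L$ with $\dist(I,\Sigma_b)\le|I|$. The resulting partition has $O(L)$ intervals. Those of level $L$ are called \emph{bad}, and their number is bounded independently of $L$. All others satisfy $\dist(I,\Sigma_b)>|I|>2^{-L}$. Let $\omega\subset\Gamma$ be the union of all elements that have a bad interval as a factor. Finally, refine the partition uniformly $n$ times and call the result $\TT_{L,n}$. Then $\#\TT_{L,n}\lesssim2^nL$, and $\TT_{L+1,n}$ refines $\TT_{L,n}$.

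\next We first estimate $u$ on $\omega$. By \v Ne\u\i berg's theorem in the form of~\cite{sne}, an operator that is bounded on a complex interpolation scale and invertible at an interior parameter is invertible at all nearby parameters. Applied to $A$, this gives $u\in\Ht^{-t}(\Gamma)$ for some $0<t<1/2$. Fix $t<t'<1/2$. Multiplication by the characteristic function of an interval or an axis-parallel rectangle is uniformly bounded on $H^{t'}$. Hence $\norm{\mathbf 1_\omega g}{H^{t'}(\Gamma)}\lesssim\norm g{1/2}$, uniformly in $L$. The embedding $H^{1/2}(\Gamma)\subset L^4(\Gamma)$ gives $\norm{\mathbf 1_\omega g}{L^2(\Gamma)}\lesssim2^{-L/4}\norm g{1/2}$. Interpolation and duality yield
\begin{align*}
 \norm{\mathbf 1_\omega u}\HH\lesssim2^{-\epsilon L}\quad\text{with }\epsilon:=(1-t/t')/4.
\end{align*}

\next On each element of $\TT_{L,n}$ outside $\omega$, approximate $u^P$ by its Taylor polynomial of degree $q$ in each variable. The sides of the element have length at most $2^{-n}s_i$. If $2^{-n}/c\le1/2$, then Lemma~\ref{lem:analytic} bounds the pointwise error by a multiple of $2^{\lambda L}(2^{-n}/c)^{q+1}$. Using the approximation zero on $\omega$, we get
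\begin{align*}
 \dist(u,\XX(\TT_{L,n},q))\le C_1\big(2^{-\epsilon L}+2^{\lambda L}(2^{-n}/c)^{q+1}\big),
\end{align*}
where $C_1$ is independent of $L$, $n$, and $q$.

\next Put $L=kq$. Choose first $k\ge2$ and then $n$ so large that the right-hand side is at most $\delta\,2^{-q}\mu_0$ for all $q\ge2$. Then $\TT_\star:=\TT_{k\bar p,n}$ satisfies \eqref{eq:compare}, and $\#\TT_\star\lesssim\bar p$. With $\bar p=p_\ell$, the bounds \eqref{eq:count} give $\#\TT_\ell\lesssim p_\ell$ and $\ell\lesssim p_\ell$. Consequently,
\begin{align*}
 N_\ell\lesssim\big((p_\ell+1)\,\#\TT_\ell\big)^{d-1}\lesssim p_\ell^{2d-2}.
\end{align*}
Both claims now follow from \eqref{eq:error}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:analytic}]
The constants $c$, $C$, and $\lambda$ may change from line to line. Let $W$ be the single-layer potential of $u$ minus the extension of $F$ to $O\setminus Z$. Then $W\in H^1_{\rm loc}(O\setminus Z)$ vanishes on $\Gamma$ and satisfies $-\Delta W=\Delta F$ off $\overline\Gamma$. Up to the sign, $u$ is the jump of its normal derivative.

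We use the following standard fact. Let $v\in H^1(B^+)$ vanish on the flat part of a half-ball $B^+$ of radius $\rho\le1$. Suppose that $\Delta v$ extends holomorphically to the concentric complex ball of radius $\rho$, with bound $M$. Then $v$ extends holomorphically to the complex ball of radius $c\rho$, where
\begin{align}\label{eq:flat}
 |v|\lesssim\rho^{-d/2}\norm v{L^2(B^+)}+\rho^2M.
\end{align}
To see this, subtract the Cauchy--Kovalevskaya solution with zero Cauchy data, and continue the harmonic remainder by odd reflection.

Let $y:=\gamma_P(x)$ and $s:=\max_is_i$, and let $\rho$ be the distance of $y$ to the relative boundary of $P$. Then $\dist(y,Z)\gtrsim s$ and $\rho\gtrsim\min_is_i$. Since $\Gamma$ is Lipschitz, the distance of $y$ to all other patches is at least $c\rho$. Let $c_1>0$ be a small constant, to be fixed below.

\next Suppose that $\rho\ge c_1s$, which is always the case for $d=2$. Apply \eqref{eq:flat} to $W$ on the two half-balls of radius $cs$ around $y$. With \eqref{eq:data} and Cauchy's estimate, this proves the claim.

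\next Suppose that $d=3$ and $\rho<c_1s$, and let $s=s_2$ without loss of generality. For small $c_1$, the edge $e$ of $P$ nearest to $y$ is given by $x_1=\alpha$ with $\alpha\in\{0,1\}$, and $s_1\le|x_1-\alpha|\simeq\rho$. Let $\tau$ be a unit vector along $e$. There is a ball $B$ of radius $c_2s$ around $\gamma_P(\alpha,x_2)$, at distance at least $cs$ from $Z$, in which $\overline\Gamma$ is invariant under translations along $\tau$. Here $c_2$ does not depend on $c_1$. We fix $c_1$ so small that $y\in\frac14B$.

By difference quotients, all derivatives $\partial_\tau^iW$ belong to $H^1_{\rm loc}(B)$, vanish on $\Gamma$, and satisfy $-\Delta\partial_\tau^iW=\partial_\tau^i\Delta F$ off $\overline\Gamma$. Given $k\in\N$, choose concentric balls $B=B_0\supset\dots\supset B_k=\frac12B$ with equally spaced radii. The Caccioppoli inequality gives
\begin{align*}
 \norm{\partial_\tau^{i+1}W}{L^2(B_{i+1})}\lesssim\frac ks\,\norm{\partial_\tau^iW}{L^2(B_i)}
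 +\frac sk\,\norm{\partial_\tau^i\Delta F}{L^2(B_i)}\quad\text{for }0\le i<k.
\end{align*}
With \eqref{eq:data}, induction on $i$ yields
\begin{align*}
 \norm{\partial_\tau^kW}{L^2(\frac12B)}\le Cs^{-\lambda}(Ck/s)^k\le Cs^{-\lambda}(C/s)^k\,k!.
\end{align*}
Apply \eqref{eq:flat} to each $\partial_\tau^kW$ on the two half-balls of radius $c\rho$ around $y$, and sum the Taylor series in the direction $\tau$. Let $\nu$ be a unit vector normal to $e$ in the plane of $P$. We find that $u(y+\xi_1\nu+\xi_2\tau)$ is holomorphic and bounded by $C\rho^{-\lambda}$ for $|\xi_1|<c\rho$ and $|\xi_2|<cs$.

It remains to pass to the variables of the patch. Since $\gamma_P$ is bilinear,
\begin{align*}
 \gamma_P(x+w)-y=w_2\,\partial_2\gamma_P(\alpha,x_2)+w_1\,\partial_1\gamma_P(x)
 +w_2\,(x_1-\alpha+w_1)\,\partial_1\partial_2\gamma_P.
\end{align*}
Let $|w_i|<c's_i$. The first term is parallel to $\tau$ and of size $O(c's)$, and the other two are of size $O(c'\rho)$. For small $c'$, the polydisc is thus mapped into the set above. Since $j_P$ is affine and $\rho\gtrsim s_1$, the claim follows.
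\end{proof}

\subsection{Remarks and extensions}
By Theorem~\ref{thm:exp} and its proof, the algorithm reaches the accuracy $\varepsilon$ after $O(|\log\varepsilon|)$ steps, with linear systems of size $O(|\log\varepsilon|^{2d-2})$. These bounds cover every space that the algorithm generates.

The proofs of Theorems~\ref{thm:2d} and~\ref{thm:3d} use no property of $A$ other than \eqref{eq:A}. They therefore hold for every Lipschitz continuous and strongly monotone operator from $\Ht^{-1/2}(\Gamma)$ to $H^{1/2}(\Gamma)$, with constants that also depend on $C_{\rm cont}$ and $C_{\rm mon}$.

We have not treated the effect of quadrature, the hyper-singular integral equation, or the FEM-BEM coupling. For $d=3$, Proposition~\ref{prop:main} compares the number of intervals with that of other tensor-product meshes. A counterpart of \eqref{eq:instance} for general anisotropic $hp$-spaces is not proved here.

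\end{document}
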